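\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\HH{{\mathbb H}}
\def\CA{{\mathcal A}}
\def\CX{{\mathcal X}}
\def\CO{{\mathcal O}}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\begin{center}
{\bf On the Thom-Boardman Loci of Gauss Maps of Theta Divisors}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\small {\bf Abstract} The Gauss map of the theta divisor of a Jacobian is locally modeled on polynomial multiplication, whose Thom-Boardman symbols were computed by Lin and Wethington. We study the Gauss map of a general principally polarized abelian variety of any dimension. We prove that, away from the points of order two, its locus of corank at least $k$ has codimension $k(k+1)/2$. This follows from an inequality for families which is sharp for Jacobians. In particular, the Jacobians form an irreducible component of the locus where the Gauss map has rank at most one along a curve. We then describe the ramification and the monodromy of the general Gauss map. Finally we extend Andreotti's form of the Torelli theorem: a general principally polarized abelian variety of dimension at least five is determined by the branch divisor of its Gauss map.}

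\section{Introduction}

This paper finds the dimensions of the first order Thom-Boardman loci of the Gauss map of a general theta divisor, and uses them to recover the abelian variety from the branch divisor of that map.

In 1958, Andreotti [5] proved the Torelli theorem by showing that, for a non-hyperelliptic curve, the branch divisor of the Gauss map is dual to the canonical curve. Adams, McCrory, Shifrin and Varley [1], [2] later took up the singularities of Gauss maps as invariants of arbitrary principally polarized abelian varieties. In dimension three, McCrory, Shifrin and Varley [14] proved that the general Gauss map is locally stable among $\Z/2$-invariant maps. In [15] they used the singularities at odd points of order two to construct modular forms vanishing on Jacobians.

For Jacobians this program leads to secant maps, and from there to polynomial multiplication [19]. The Thom-Boardman symbols of multiplication maps were found by Lin and Wethington [13]. That method needs a curve. For a general abelian variety of large dimension, to our knowledge, even the dimensions of the first order loci were not known. These loci also occur at the boundary of the rank strata of the theta-null divisor; see Agostini and Chua [3, Section 4.2].

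We now fix notation and state the results. Let $(A,\Theta)$ be a complex principally polarized abelian variety (ppav) of dimension $g\ge 3$, with $\Theta$ symmetric. Write $\CA_g$ for the moduli space, and put $N=\dim \CA_g=g(g+1)/2$. The {\it Gauss map}
$$\gamma:\Theta^{sm}\longrightarrow \PP(T_0^*A)=\PP^{g-1}$$
sends a smooth point to its tangent hyperplane, translated to the origin. For $1\le k\le g-1$ its {\bf Thom-Boardman locus} is
$$\Sigma^k=\{x\in\Theta^{sm} : \dim\ker d\gamma_x\ge k\}.$$
Thus $\Sigma^k$ consists of the points at which the Thom-Boardman symbol begins with an entry $\ge k$.

Let $\theta$ be a local equation of $\Theta$ in linear coordinates. Then $d\gamma_x$ is the Hessian of $\theta$ restricted to the tangent hyperplane. Since this is a symmetric form, every component of $\Sigma^k$ has codimension at most $\binom{k+1}{2}$. The Hessian form vanishes at a smooth point of $\Theta$ lying in $A[2]$, so such a point lies in every $\Sigma^k$. Our first theorem says that in general these points are the only source of excess dimension. Here \lq\lq general" means outside a proper Zariski closed subset.

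\begin{thm}\label{general}
Let $(A,\Theta)$ be a general ppav. For every $k$, the locus $\Sigma^k\setminus A[2]$ is empty or of pure codimension $\binom{k+1}{2}$ in $\Theta$. It is nonempty if $\binom{k+1}{2}<g-1$.
\end{thm}

A ppav is {\it Hodge generic} if its Mumford-Tate group is $GSp_{2g}$. Such a ppav has endomorphism ring $\Z$, so it is simple. An irreducible subvariety of $\CA_g$ is called Hodge generic if it contains such a point. Theorem \ref{general} comes from an inequality for all these subvarieties.

\begin{thm}\label{family}
Let $M\subseteq\CA_g$ be an irreducible Hodge generic subvariety, and let $(A,\Theta)$ be a general point of $M$. If $Z$ is an irreducible component of $\Sigma^k$ which is not a torsion point, then
$$\codim_\Theta Z+\codim_{\CA_g}M\ \ge\ \binom{k+1}{2}.$$
\end{thm}

Jacobians attain this bound for $k=g-2$. This gives a weak solution of the Schottky problem in terms of Thom-Boardman loci. It is parallel to the solutions of Andreotti and Mayer [6] by the singular locus of $\Theta$, and of Codogni and Kr\"amer [8] by the degree of $\gamma$.

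\begin{cor}\label{schottky}
Let $\mathcal G_g\subseteq\CA_g$ be the closure of the set of ppavs whose Gauss map has rank at most one along some curve in $\Theta^{sm}$. Every Hodge generic component of $\mathcal G_g$ has dimension at most $3g-3$, and the closure of the Jacobian locus is one of them.
\end{cor}

A general theta divisor is smooth [6]. When $\Theta$ is smooth, $\gamma^*\CO(1)=\CO_\Theta(\Theta)$, so $\gamma$ is finite of degree $g!$. Its {\it ramification divisor} $R=\{\det d\gamma=0\}$ is then linearly equivalent to $(g+1)\Theta|_\Theta$. For any ppav we define the {\it branch locus} $B\subset \PP^{g-1}$ as the closure of $\gamma(\Sigma^1)$.

\begin{thm}\label{structure}
Let $(A,\Theta)$ be a general ppav of dimension $g\ge4$.
\begin{enumerate}
\item The divisor $R$ is irreducible and normal, and $\gamma$ has a fold at its general point.
\item The map $R/\{\pm1\}\to B$ is the normalization of $B$. Hence $B$ is an irreducible hypersurface of degree $(g+1)!/2$.
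\item The monodromy group of $\gamma$ is the Weyl group of type $D_{g!/2}$.
\end{enumerate}
\end{thm}

\begin{thm}\label{torelli}
Let $(A,\Theta)$ be a general ppav of dimension $g\ge5$. Any ppav of dimension $g$ whose branch locus is projectively equivalent to that of $(A,\Theta)$ is isomorphic to $(A,\Theta)$.
\end{thm}

We do not determine the higher entries of the Thom-Boardman symbols of a general Gauss map beyond the folds. We do not prove that $\Sigma^k$ is reduced for $k\ge2$, and our proof of Theorem \ref{torelli} does not cover $g=4$.

The main difficulty is that a theta divisor has only $N$ moduli, so the usual transversality theorems do not apply. No local argument with the heat equation can replace them. Indeed, take $F(x)=x_1^3+\cdots+x_{g-1}^3$. The heat flow of $y-F(x)$ only adds linear terms, so the Gauss map of its zero set always has corank $k$ in codimension $k$.

We use a global argument instead. By the heat equation, the Hessian of $\theta$ is part of a conormal vector to the universal theta divisor. If $\Sigma^k$ is too large, this covector is constant along submanifolds of positive dimension. These submanifolds lie in unexpectedly small affine subspaces of the uniformizing space, which the Ax-Schanuel theorem forbids.

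The use of the heat equation to produce conormal vectors goes back to [6], and was developed by Ciliberto and van der Geer [7]. The construction of the affine subspaces is a variant of the classical linearity of the fibers of Gauss maps [11]. We use the Ax-Schanuel theorem of Mok, Pila and Tsimerman [17] in the mixed form due to Gao [10]. Other applications of it to subvarieties of $\CA_g$ are in Gao's appendix to [4] and in [12].

Section 2 treats Jacobians by means of multiplication maps. In Section 3 we prove a dimension estimate for points with a common Gauss image, and deduce Theorems \ref{general} and \ref{family} and Corollary \ref{schottky}. In Section 4 we apply the same estimate to pairs of points and prove Theorems \ref{structure} and \ref{torelli}.

\section{The Gauss Map of a Jacobian}

Let $\mu_{a,b}:\C^a\times\C^b\to\C^{a+b}$ be the multiplication of monic polynomials of degrees $a$ and $b$. Lin and Wethington [13] proved that its Thom-Boardman symbol at the origin is the sequence $I(a,b)$ of successive divisors in the Euclidean algorithm on $a$ and $b$, each repeated as often as the corresponding quotient. We put $I(a,b)=(0)$ if $ab=0$. The first entry is always $\min(a,b)$.

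Let $C$ be a smooth curve of genus $g$, and write $n=g-1$. The smooth points of its theta divisor are the effective divisors $D$ of degree $n$ with $h^0(D)=1$. For such a $D$ there is a unique effective $D'$ with $D+D'\in|K_C|$, and $\gamma(D)=D+D'$. The next proposition records the link between Gauss maps and multiplication that motivated [13] and [19].

\begin{prop}\label{jac}
Write $D=\sum a_pp$ and $D'=\sum b_pp$. The Thom-Boardman symbol of $\gamma$ at $D$ is the termwise sum of the sequences $I(a_p,b_p)$. In particular $\dim\ker d\gamma_D=\sum_p\min(a_p,b_p)$.
\end{prop}

\begin{proof}
The fiber of $\gamma$ through $D$ is, near $D$, the scheme of subdivisors of $D+D'$ of degree $n$. This is the fiber of the addition map $C^{(n)}\times C^{(n)}\to C^{(2n)}$ through $(D,D')$. In local coordinates at the points $p$, addition is the product of the maps $\mu_{a_p,b_p}$. The symbol depends only on the local algebra of the fiber, so it is the symbol of this product.

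In suitable coordinates any ideal is generated by some of the variables together with functions of order at least two in the other variables. Its critical extension adjoins the first derivatives of those functions. This operation commutes with sums of ideals in disjoint sets of variables. So the symbol of a product of maps is the sum of their symbols.
\end{proof}

\begin{cor}\label{jacdim}
For every Jacobian and every $k$ we have $\dim\Sigma^k\ge g-1-k$.
\end{cor}

\begin{proof}
Consider
$$X=\{(D_1,D_2,D_3)\in C^{(k)}\times C^{(n-k)}\times C^{(n-k)}: 2D_1+D_2+D_3\in|K_C|\}.$$
The subvariety $|K_C|\subset C^{(2n)}$ is smooth of codimension $n$. Hence every component of $X$ has dimension at least $(2n-k)-n=n-k$.

The curve $C$ has an odd theta characteristic $D_0$ with $h^0(D_0)=1$ [18, Chapter IIIb, \S1]. Writing $D_0=D_1+D_2$ gives a point $(D_1,D_2,D_2)$ of $X$. Near this point, the map $(D_1,D_2,D_3)\mapsto D_1+D_2$ has finite fibers and takes values in $\Theta^{sm}$. By Proposition \ref{jac} its image lies in $\Sigma^k$.
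\end{proof}

\section{Proofs of Theorems \ref{general} and \ref{family}}

\subsection{The Ax-Schanuel theorem}

We work on the fine moduli space $\CA=\Gamma_g(4)\backslash\HH_g$, with universal family $\CX\to\CA$. The function
$$\theta(z,\tau)=\sum_{v\in\Z^g}\exp(\pi i\,v^t\tau v+2\pi i\,v^tz)$$
defines the universal theta divisor $\boldsymbol\Theta\subset\CX$, which has dimension $N+g-1$. By the heat equation,
\begin{equation}\label{heat}
d\theta=\sum_j\frac{\partial\theta}{\partial z_j}\,dz_j+\frac1{4\pi i}\sum_{j,l}\frac{\partial^2\theta}{\partial z_j\partial z_l}\,d\tau_{jl}.
\end{equation}

Let $m=1$ or $2$, and let $\CX^m$ be the $m$-fold fiber power of $\CX$ over $\CA$. It has a uniformization $u:\Omega\to\CX^m$, where $\Omega=(\C^g)^m\times\HH_g$. This is an open subset of the vector space
$$E=(\C^g)^m\oplus\{\text{symmetric $g\times g$ matrices}\}.$$
An irreducible closed subvariety $W\subseteq\CX^m$ is {\it bi-algebraic} if the analytic components of $u^{-1}(W)$ are open subsets of algebraic subvarieties of $E$. We use two results of Gao.

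\begin{thm}\label{gao}
\begin{enumerate}
\item {\rm([10, Theorem 1.1])} Let $L\subseteq E$ and $S\subseteq\CX^m$ be closed algebraic subvarieties, and let $F$ be an irreducible analytic component of $L\cap u^{-1}(S)$. Let $W$ be the smallest bi-algebraic subvariety containing $u(F)$. Then
$$\dim L+\dim S\ge\dim F+\dim W.$$
\item {\rm([9, Section 3]; see also [10, Section 3])} The image of a bi-algebraic subvariety in $\CA$ is weakly special. Over this image, up to a finite cover, the subvariety is a translate of an abelian subscheme by a torsion section and by a constant section of the isotrivial part.
\end{enumerate}
\end{thm}

For $m=2$ these statements follow from those for the universal abelian variety of dimension $2g$, by means of $A\mapsto A\times A$.

Call a point $(A,x_1,\dots,x_m)$ of $\CX^m$ {\it free} if $A$ is Hodge generic and $x_1,\dots,x_m$ are linearly independent over $\Z$. For $m=1$ the last condition says that $x_1$ is not torsion.

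\begin{lem}\label{free}
Let $S\subseteq\CX^m$ be an irreducible locally closed subvariety containing a point with $A$ Hodge generic. Then exactly one of the following holds.
\begin{enumerate}
\item Free points are dense in $S$ for the classical topology.
\item A fixed nontrivial relation $a_1x_1+\cdots+a_mx_m=0$, with $a_i\in\Z$, holds on all of $S$.
\end{enumerate}
\end{lem}

\begin{proof}
The points which are not free form a countable union of closed subvarieties. These are the preimages of the proper special subvarieties of $\CA$, and the loci defined by such relations. No subvariety of the first kind contains $S$. If none of the second kind does, Baire's theorem gives the first alternative.
\end{proof}

\begin{lem}\label{as}
Let $L\subseteq E$ be an affine subspace and $S\subseteq\CX^m$ a subvariety. Let $F\subseteq L\cap u^{-1}(S)$ be a connected locally closed complex submanifold. Suppose that $u(F)$ contains a free point and that $\tau$ is not constant on $F$. Then
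$$\dim L-\dim F\ge\dim E-\dim S.$$
\end{lem}

\begin{proof}
Replace $S$ by its closure and $F$ by a component of $L\cap u^{-1}(S)$ containing it. Let $W$ be as in Theorem \ref{gao}. The image of $W$ in $\CA$ is weakly special, has positive dimension and contains a Hodge generic point. As $PSp_{2g}$ is simple, this image is $\CA$.

The family $\CX^m\to\CA$ has no isotrivial part. So $W$ is a torsion translate of an abelian subscheme. A Hodge generic $A$ has endomorphism ring $\Z$, so a proper subvariety of this form satisfies a nontrivial integral relation and has no free point. Hence $W=\CX^m$, and the inequality is that of Theorem \ref{gao}.
\end{proof}

\subsection{Points with a common Gauss image}

\begin{lem}\label{finite}
If $A$ is simple, the fibers of $\gamma:\Theta^{sm}\to\PP^{g-1}$ are finite.
\end{lem}

\begin{proof}
Suppose that an irreducible curve lies in the fiber over $[\xi]$. The invariant one-form $\xi$ restricts to zero on this curve. It therefore vanishes on the abelian subvariety generated by the differences of points of the curve. This subvariety is nonzero and proper, a contradiction.
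\end{proof}

For $w=(z_1,\dots,z_m,\tau)\in\Omega$, where now each $z_i$ lies in $\C^g$, put $\theta_i(w)=\theta(z_i,\tau)$. Let $q_i(w)$ be the Hessian of $\theta(\cdot,\tau)$ at $z_i$. The following estimate is the key to the paper.

\begin{prop}\label{key}
Let $S\subseteq\CX^m$ be an irreducible locally closed subvariety containing a free point. Suppose that at every point of $S$ the $x_i$ are smooth points of $\Theta$ with the same tangent hyperplane $H$.

Let $\widetilde S\subset\Omega$ be a connected submanifold which $u$ maps isomorphically onto a classical open subset of $S$. Let $c_1,\dots,c_m$ be nowhere vanishing holomorphic functions on $\widetilde S$, and let $1\le k\le g-1$. If the form $(\sum c_iq_i)|_H$ has corank at least $k$ at every point of $\widetilde S$, then
$$\dim S\le N+g+m-2-\binom{k+1}{2}.$$
\end{prop}

\begin{proof}
Put $Y=\widetilde S\times\C^*$, let $w:Y\to E$ be the projection to $\widetilde S$, and define
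$$p:Y\to E^*,\qquad p(w,s)=s\sum_i c_i(w)\,d\theta_i(w).$$
Write elements of $E^*$ as $(\xi_1,\dots,\xi_m,q)$, where the $\xi_i$ are linear forms and $q$ is a quadratic form on $\C^g$. By \eqref{heat}, $p$ takes values in the variety $T$ of tuples such that the $\xi_i$ are nonzero with a common kernel $H$, and $q|_H$ has corank at least $k$. We have
$$\dim T=(g+m-1)+N-\binom{k+1}{2},\qquad \dim Y=\dim S+1.$$
So it is enough to show that the maximal rank $\rho$ of $dp$ equals $\dim Y$.

Suppose that $\rho<\dim Y$. By Lemma \ref{free} there is a point $y_0\in Y$ at which $dp$ has rank $\rho$ and such that $u(w(y_0))$ is free. By the constant rank theorem, a small neighborhood of $y_0$ maps submersively onto a submanifold of $E^*$ of dimension $\rho$. Let $P\subseteq E^*$ be the tangent space to this submanifold at $p(y_0)$. Let $F$ be a small connected neighborhood of $y_0$ in the fiber of $p$. Then
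$$\dim F=\dim Y-\rho>0,\qquad dp(T_yY)=P\quad\text{for all } y\in F.$$
Since $s\,\partial p/\partial s=p\ne0$, the map $w$ is an immersion on $F$. After shrinking $F$ we may assume that it is an embedding.

Each $\theta_i$ vanishes on $\widetilde S$. Hence the one-form $\langle p,dw\rangle$ is zero on $Y$, and so is its exterior derivative. For $y\in F$, $\delta\in T_yF$ and $\delta'\in T_yY$, this gives
$$\langle dp(\delta'),dw(\delta)\rangle=\langle dp(\delta),dw(\delta')\rangle=0.$$
Thus $dw(\delta)$ lies in the annihilator $P^\perp\subseteq E$. It follows that $w(F)$ lies in the affine subspace $L=w(y_0)+P^\perp$, and
\begin{equation}\label{excess}
\dim L-\dim F=(\dim E-\rho)-(\dim Y-\rho)=\dim E-\dim S-1.
\end{equation}

By \eqref{excess} and Lemma \ref{as}, $\tau$ is constant on $F$. So $u(w(F))$ lies in $A^m$ for a single Hodge generic $A$. As $p$ is constant on $F$, the hyperplane $H$ is constant as well. By Lemma \ref{finite} each $x_i$ is then constant on $F$. This contradicts $\dim F>0$.
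\end{proof}

\subsection{The dimensions of the loci}

The loci $\Sigma^k$ are the fibers of an algebraic subset $\boldsymbol\Sigma^k$ of the locus where $\boldsymbol\Theta\to\CA$ is smooth.

\begin{proof}[Proof of Theorem \ref{family}]
Replace $M$ by a component of its preimage in $\CA$. Consider the finitely many irreducible components $S$ of $\boldsymbol\Sigma^k|_M$ which dominate $M$. Over a general point of $M$, the locus $\Sigma^k$ is the union of their fibers, and the fiber of $S$ has pure dimension $\dim S-\dim M$.

If $S$ has no free point, its fibers are finite sets of torsion points by Lemma \ref{free}. Otherwise Proposition \ref{key}, with $m=1$ and $c_1=1$, gives $\dim S\le N+g-1-\binom{k+1}{2}$. A component $Z$ of the fiber then satisfies
$$\codim_\Theta Z=g-1-\dim S+\dim M\ge\binom{k+1}{2}-(N-\dim M).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Take $M=\CA$ in the preceding proof. The components with a free point give components of $\Sigma^k$ of codimension at least $\binom{k+1}{2}$. Equality holds because $\Sigma^k$ is a symmetric degeneracy locus.

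A dominant component without free points is a torsion section contained in $\boldsymbol\Theta$. Write it locally as $z=\tau a+b$ with $a,b\in\Q^g$. Then
$$\sum_{v\in a+\Z^g}\exp(\pi i\,v^t\tau v)\exp(2\pi i\,v^tb)=0\quad\text{for all }\tau.$$
The Fourier modes indexed by $v$ and $v'$ agree only if $v'=\pm v$. So the terms must cancel in such pairs. This forces $2a\in\Z^g$ and $\exp(4\pi i\,v^tb)=-1$ for all $v\in a+\Z^g$, whence $2b\in\Z^g$. The section therefore lies in $A[2]$.

Finally, an odd point of order two lies on the smooth divisor $\Theta$, and hence in $\Sigma^k$. If $\binom{k+1}{2}<g-1$, a component of $\Sigma^k$ through this point has positive dimension, so it is not contained in $A[2]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{schottky}]
The condition defining $\mathcal G_g$ is the constructible condition $\dim\Sigma^{g-2}\ge1$. It therefore holds at the general point of each component $M$. If $M$ is Hodge generic, Theorem \ref{family} gives
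$$\codim M\ge\binom{g-1}{2}-(g-2)=\binom{g-2}{2}=N-(3g-3).$$
By Corollary \ref{jacdim} the Jacobian locus lies in $\mathcal G_g$. It has dimension $3g-3$. It is Hodge generic, since the monodromy of the universal curve is the full symplectic group. So any component containing it is Hodge generic, and equals its closure.
\end{proof}

\section{Proofs of Theorems \ref{structure} and \ref{torelli}}

In this section $g\ge4$ and $n=g-1$. We replace $\CA$ by a nonempty Zariski open subset over which $\Theta$ is smooth and Theorem \ref{general} holds, and we shrink it further when needed. In particular $\Sigma^2$ has codimension at least three in $\Theta$. This includes the points of order two, because $n\ge3$.

\subsection{The ramification divisor}

\begin{lem}\label{local}
Let $S\subset\boldsymbol\Sigma^1$ be an irreducible subvariety dominating $\CA$, of codimension $c\le2$ in $\boldsymbol\Theta$. At a general point of $S$ the divisor $R$ is smooth. If $c=1$, then $\gamma$ has a fold there.
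\end{lem}

\begin{proof}
After shrinking $S$ we may assume the following. The map $S\to\CA$ is smooth, and $d\gamma$ has corank one along $S$. The local algebra of $\gamma$ has constant length $\ell\ge2$ along $S$. Since $\gamma$ is finite, we may also assume that it is an immersion on the fibers of $S\to\CA$.

Fix a point of $S$, lying over $\tau_0$. Choose affine coordinates $(x,y)\in\C^n\times\C$ centered at this point, in which the tangent hyperplane is $y=0$. Write $\theta=h\cdot(y-f(x,\tau))$ with $h$ a unit. Subscripts on $f$ and $h$ will denote derivatives in the $x$-directions. The Gauss map is $x\mapsto\nabla f$. Its local algebra is $Q=\C\{x\}/J$, where $J=(f_1,\dots,f_n)$ at $\tau=\tau_0$. Let $U\subseteq Q$ be the image of the affine linear functions of $x$. We claim that
\begin{equation}\label{claim}
\dim U\le c+1,\qquad f_{ij}\in U\quad\text{for all }i,j.
\end{equation}

Take an arc $(x(s),\tau(s))$ in $S$ through our point, and put $p(s)=\nabla f(x(s),\tau(s))$. For each $s$, the function $f(x,\tau(s))-p(s)\cdot x$ has a critical point at $x(s)$ of corank one and Milnor number $\ell$. By the splitting lemma with parameters it equals a constant plus $w_1^{\ell+1}+w_2^2+\cdots+w_n^2$, in coordinates $w$ depending holomorphically on $s$. Differentiating at $s=0$ gives
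\begin{equation}\label{trivial}
\partial_{\dot\tau}f-\dot p\cdot x\in\C+J.
\end{equation}
For arcs with constant $\tau$, the vectors $\dot p$ fill a space of dimension $n-c$. Hence $\dim U\le c+1$.

Every $\dot\tau$ lifts to an arc in $S$, so \eqref{trivial} also shows that $\partial_{\dot\tau}f\in U$ for all $\dot\tau$. By \eqref{heat} we can choose $\dot\tau$ with $\partial_{\dot\tau}\theta=\partial^2\theta/\partial x_i\partial x_j$. Restricting this identity to $y=f$ gives
$$\partial_{\dot\tau}f=f_{ij}+(h_if_j+h_jf_i)/h\equiv f_{ij}\pmod J.$$
This proves \eqref{claim}.

Now fix $\tau=\tau_0$, and arrange that the kernel of the Hessian of $f$ at $0$ is spanned by $e_1$. The Hessian is then nondegenerate on $H'=\langle e_2,\dots,e_n\rangle$. The equations $f_2=\cdots=f_n=0$ define a smooth curve
$$\Gamma(t)=te_1+\beta(t),\qquad \beta(t)\in H',\quad\beta(t)=O(t^2).$$
Restriction to this curve identifies $Q$ with $\C[t]/(t^\ell)$, and $f_1(\Gamma(t))$ has order $\ell$. The space $U$ is spanned by $1$, $t$ and the components of $\beta$. Let $P(t)=\sum P_jt^j$ be the Hessian matrix of $f$ at $\Gamma(t)$. By \eqref{claim} its entries lie in $U$ modulo $t^\ell$. Differentiating $\nabla f(\Gamma(t))=f_1(\Gamma(t))e_1$ gives
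\begin{equation}\label{curve}
P(t)\,(e_1+\beta'(t))=t^{\ell-1}\varepsilon(t)\,e_1,\qquad\varepsilon(0)\ne0.
\end{equation}

Suppose first that $\dim U\le2$, which is the case if $c=1$. Then $U=\langle1,t\rangle$ and $\beta\equiv0$ modulo $t^\ell$. The first row of $P_0$ is zero. So the first component of \eqref{curve} gives $f_{11}\equiv\varepsilon(0)t^{\ell-1}$ modulo $t^\ell$. As $f_{11}\in U$, we get $\ell=2$. Thus $\gamma$ has a fold, and $R$ is smooth at the point.

It remains to treat $\dim U=3$. Then $\ell\ge3$, and $U=\langle1,t,\varphi\rangle$ with $\varphi=t^r+\cdots$ and $2\le r\le\ell-1$. We have $\beta\equiv\varphi\, b$ modulo $t^\ell$ for a nonzero $b\in H'$. The coefficient of $t^{r-1}$ in \eqref{curve} gives
$$P_{r-1}e_1+rP_0b=0.$$
Since $P_0b\ne0$, we have $P_{r-1}\ne0$. But elements of $U$ have no terms of degree $j$ with $2\le j<r$. Hence $r=2$ and $P_1e_1\ne0$. This says that $df_{11}(0)\ne0$. The differential of the Hessian determinant at $0$ is a nonzero multiple of $df_{11}(0)$, so $R$ is smooth at the point.
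\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}(1)]
Apply Lemma \ref{local} to the dominant components of the relative singular locus of the family of divisors $R$. It shows that, for a general ppav, the singular locus of $R$ has codimension at least three in $\Theta$. A hypersurface in a smooth variety which is smooth in codimension one is normal. Since $R$ is ample, it is connected, and hence irreducible. The statement on folds is the case $c=1$ of the lemma.
\end{proof}

\subsection{The branch divisor}

Since $\Theta$ is symmetric, $R=-R$ and $\gamma(-x)=\gamma(x)$.

\begin{lem}\label{isog}
Suppose that $R$ is reduced and irreducible. If $R+t=R$ with $t\in A$, then $t=0$. If $a$ and $b$ are nonzero integers with $[a](R)=[b](R)$, then $a=\pm b$.
\end{lem}

\begin{proof}
Suppose that $R+t=R$ and $t\ne0$. Then $\Theta\cap(\Theta+t)$ is an effective divisor on $\Theta$ containing $R$. It is numerically equivalent to $\Theta|_\Theta$, while $R\sim(g+1)\Theta|_\Theta$. This is impossible.

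It follows that $[a]$ is birational from $R$ onto its image. Otherwise, for some nonzero $t\in A[a]$, a dense set of points $x\in R$ would satisfy $x+t\in R$. So the homology class of $[a](R)$ is $a^{2(g-2)}[R]$. The same holds for $b$, which gives the second statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}(2)]
The family $\mathbf R=\boldsymbol\Sigma^1$ is irreducible of dimension $N+g-2$. It maps finitely onto the family $\mathbf B$ of branch divisors. Suppose that this map has degree greater than two. Then $\mathbf R\times_{\mathbf B}\mathbf R\subset\CX^2$ has an irreducible component $S$ which dominates both factors and is not contained in $\{x_2=\pm x_1\}$. We have $\dim S=N+g-2$.

At a general point of $S$, the differential $d\gamma$ has corank one at both $x_1$ and $x_2$. Moreover $B$ is smooth at the common image, and $R\to B$ is \'etale at both points. So $d\gamma_{x_1}$ and $d\gamma_{x_2}$ have the same image, namely the tangent space to $B$. The kernel of a symmetric form is the annihilator of its image. Hence $q_1|_H$ and $q_2|_H$ have the same kernel $K$, which is a line.

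Both forms are nondegenerate on $H/K$, which has dimension $g-2>0$. So the polynomial $\det(q_2-cq_1)$ on $H/K$ has a nonzero root $c$. On a suitable open set $\widetilde S$ we can choose this root holomorphically. The form $(q_2-cq_1)|_H$ then has corank at least two. If $S$ had a free point, Proposition \ref{key} with $m=k=2$ would give $\dim S\le N+g-3$, which is false.

By Lemma \ref{free}, a nontrivial relation $ax_1+bx_2=0$ therefore holds on $S$. Let $S_0$ be a component of a general fiber of $S\to\CA$. It maps onto $R$ under both projections, and it is not contained in $\{x_2=\pm x_1\}$. Hence $ab\ne0$ and $[a](R)=[b](R)$. By Lemma \ref{isog}, $a=\pm b$. So $x_2=\pm x_1+t$ on $S_0$, for a fixed sign and a fixed torsion point $t$. Then $R+t=R$, so $t=0$, a contradiction.

Thus $R\to B$ has degree two for a general ppav. The map $R/\{\pm1\}\to B$ is finite and birational, and its source is normal. Finally $2\deg B=R\cdot\Theta^{g-2}=(g+1)\,g!$.
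\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}(3)]
Put $d=g!/2$. A general fiber of $\gamma$ consists of points $\pm x_1,\dots,\pm x_d$, and the monodromy acts on them by signed permutations. The group $\pi_1(\PP^{g-1}\setminus B)$ is generated by meridians around general points of $B$. By parts (1) and (2), such a point has exactly two ramified preimages. They are distinct, they are exchanged by $-1$, and both are folds. So each meridian acts as a reflection in a root $e_i\pm e_j$ of $D_d$.

The monodromy group is transitive on the $2d$ points, because $\Theta$ is irreducible. The roots of its reflections thus form a subsystem of $D_d$ connecting all $d$ indices. Such a subsystem is $A_{d-1}$, up to changes of sign, or $D_d$. The Weyl group of $A_{d-1}$ has two orbits on the $2d$ points. So the group is $W(D_d)$.
\end{proof}

\subsection{Recovering the abelian variety}

\begin{proof}[Proof of Theorem \ref{torelli}]
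Let $\CA^\circ\subseteq\CA_g$ be a nonempty Zariski open set on which $\Theta$ is smooth and Theorem \ref{structure} holds. Suppose first that $(A,\Theta)$ and $(A',\Theta')$ both lie in $\CA^\circ$. A projective equivalence $B\to B'$ lifts to the normalizations, so we may identify
$$X=R/\{\pm1\}=R'/\{\pm1\}.$$
Remove from $X$ the images of the points of order at most two of both $R$ and $R'$, and call the result $X^\circ$. Its preimages $R^\circ$ and $R'^\circ$ are connected unramified double covers of $X^\circ$.

Apply the Lefschetz theorem to the ample divisors $\Theta\subset A$ and $R\subset\Theta$. It shows that $\pi_1(R)=\pi_1(A)$, and that the restriction $H^2(A,\Z)\to H^2(R,\Z)$ is injective. Locally $R$ is a hypersurface of dimension $g-2\ge3$. So the link of each of its points is simply connected [16, Theorem 5.2]. By van Kampen's theorem, $\pi_1(R^\circ)=\pi_1(R)\cong\Z^{2g}$.

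The group $\pi_1(X^\circ)$ is therefore an extension of $\Z/2$ by $\Z^{2g}$, with $\Z/2$ acting by $-1$. Any other subgroup of index two contains a nonzero element of $\Z^{2g}$ and an element acting on it by $-1$. So $\pi_1(R^\circ)$ is the only abelian subgroup of index two. The same is true of $\pi_1(R'^\circ)$. Hence the two covers are isomorphic. By normality we obtain an isomorphism $\phi:R\to R'$ over $X$.

The map $\phi$ induces an isomorphism of integral Hodge structures
$$H^1(A',\Z)=H^1(R',\Z)\longrightarrow H^1(R,\Z)=H^1(A,\Z),$$
and hence an isomorphism $\psi:A\to A'$. Since $H^2=\bigwedge^2H^1$ for abelian varieties, the class $\psi^*[\Theta']$ restricts on $R$ to $\phi^*([\Theta']|_{R'})$. Both this class and $[\Theta]|_R$ are the pullback of the hyperplane class of $B$. By injectivity, $\psi^*[\Theta']=[\Theta]$. So the two ppavs are isomorphic.

It remains to allow $(A',\Theta')\notin\CA^\circ$. The pairs in $\CA^\circ\times(\CA_g\setminus\CA^\circ)$ with projectively equivalent branch loci form a constructible set. By what we have just proved, this set projects injectively to the second factor. So it has dimension less than $N$. Removing the closure of its first projection from $\CA^\circ$ leaves a nonempty open set on which the theorem holds.
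\end{proof}

\bigskip
\begin{center}
{\bf References}
\end{center}

{\small
\begin{enumerate}
\item M. Adams, C. McCrory, T. Shifrin, R. Varley, Symmetric Lagrangian singularities and Gauss maps of theta divisors, Lecture Notes in Math., vol 1462, Springer, 1991.

\item M. Adams, C. McCrory, T. Shifrin, R. Varley, Invariants of Gauss maps of theta divisors, Proc. Sympos. Pure Math., vol 54, Amer. Math. Soc., 1993.

\item D. Agostini, L. Chua, On the Schottky problem for genus five Jacobians with a vanishing theta null, arXiv:1905.09366.

\item Y. Andr\'e, P. Corvaja, U. Zannier, The Betti map associated to a section of an abelian scheme (with an appendix by Z. Gao), Invent. Math., vol 222, 2020.

\item A. Andreotti, On a theorem of Torelli, Amer. J. Math., vol 80, 1958.

\item A. Andreotti, A. Mayer, On period relations for abelian integrals on algebraic curves, Ann. Scuola Norm. Sup. Pisa, vol 21, 1967.

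\item C. Ciliberto, G. van der Geer, Andreotti-Mayer loci and the Schottky problem, Doc. Math., vol 13, 2008.

\item G. Codogni, T. Kr\"amer, Semicontinuity of Gauss maps and the Schottky problem, Math. Ann., vol 382, 2022.

\item Z. Gao, A special point problem of Andr\'e-Pink-Zannier in the universal family of abelian varieties, Ann. Sc. Norm. Super. Pisa, vol 17, 2017; arXiv:1407.5578.

\item Z. Gao, Mixed Ax-Schanuel for the universal abelian varieties and some applications, Compositio Math., vol 156, 2020; arXiv:1806.01408.

\item P. Griffiths, J. Harris, Algebraic geometry and local differential geometry, Ann. Sci. \'Ecole Norm. Sup., vol 12, 1979.

\item S. Grushevsky, G. Mondello, R. Salvati Manni, J. Tsimerman, Compact subvarieties of the moduli space of complex abelian varieties, arXiv:2404.06009.

\item J. Lin, J. Wethington, On the Thom-Boardman symbols for polynomial multiplication maps, arXiv:0902.1518.

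\item C. McCrory, T. Shifrin, R. Varley, The Gauss map of a genus three theta divisor, Trans. Amer. Math. Soc., vol 331, 1992.

\item C. McCrory, T. Shifrin, R. Varley, Siegel modular forms generated by invariants of cubic hypersurfaces, J. Algebraic Geom., vol 4, 1995.

\item J. Milnor, Singular Points of Complex Hypersurfaces, Ann. of Math. Studies, vol 61, Princeton, 1968.

\item N. Mok, J. Pila, J. Tsimerman, Ax-Schanuel for Shimura varieties, Ann. of Math., vol 189, 2019.

\item D. Mumford, Tata Lectures on Theta II, Birkh\"auser, Boston, 1984.

\item J. Wethington, On computing the Thom-Boardman symbols for polynomial multiplication maps, Ph.D. thesis, University of Georgia, 2002.
\end{enumerate}
}

\end{document}
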